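\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}

\title{Commensurated Subgroups of Isotropic Groups\\ over Global Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a simply connected absolutely almost simple group of $K$-rank at least $2$ over a global function field $K$.
We show that an infinite subgroup of $G(K)$ commensurated by an $S$-arithmetic group is $S'$-arithmetic for some set of places $S'$.
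This solves the Margulis--Zimmer commensurated subgroup problem for these groups in every positive characteristic, including $2$ and $3$.
\end{abstract}

\section{Introduction}

By a theorem of G.~Margulis~\cite{margulis}, a normal subgroup of an $S$-arithmetic group of $S$-rank at least $2$ is finite or has finite index.
There are more \emph{commensurated} subgroups, that is, subgroups commensurable with all their conjugates: one example is $\SL(n,\F_q[t])$ in $\SL(n,\F_q[t,t^{-1}])$.
In the late 1970s Margulis and R.~Zimmer asked whether every infinite commensurated subgroup is $S'$-arithmetic for some $S'\subset S$.
The problem is recorded for all global fields in~\cite{sw}, where a positive answer is called the \emph{standard description}.

The first result is due to T.~N.~Venkataramana~\cite{venkataramana}, who treated the groups $G(\Z)$ of $\mathbb Q$-rank at least $2$.
Y.~Shalom and G.~Willis~\cite{sw} settled the case of Chevalley groups over number fields, except for $\SL_2$ over $\mathbb Q$ and over imaginary quadratic fields.
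Recently Shalom, Venkataramana and Willis~\cite{svw} obtained the standard description for all irreducible non-uniform lattices in real semisimple groups of higher rank, and for the $S$-arithmetic groups containing such a lattice as the group of integral points.
The problem is also tied to a question of Greenberg and Shalom on discrete groups with dense commensurator, see~\cite{bfmv,fmv}.

Much less is known over function fields.
The method of~\cite{sw} rests on a fixed point statement, the outer commensurator-normalizer property.
As observed there, this property fails for infinite linear groups of positive characteristic.
Shalom and Willis also remark that in some lattices of positive characteristic every commensurated subgroup is nevertheless commensurable with a normal one.
We are not aware of a general result.

Here the standard description is proved for all simply connected absolutely almost simple groups of $K$-rank at least $2$ over a global function field $K$ (Theorem~\ref{main}).
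The characteristic and the set $S$ are arbitrary, and the commensurated subgroup is only required to lie in $G(K)$.
Groups of $K$-rank $0$ and $1$ are not covered.

The proof resembles the extraction of transvections which L.~Danilevich~\cite[\S7]{danilevich}, following R.~Preusser~\cite{preusser}, uses for orthogonal groups of Witt index $2$.
There a commutator of the given element $\phi$ with a suitable elementary element $\tau$ is brought into a parabolic subgroup.
Further commutators move it into the unipotent radical and then into a root subgroup, and the level is computed by polarization, with no division by $2$.
In a commensurated subgroup, commutators with $\tau$ are allowed only on a subgroup of finite index depending on $\tau$, so $\tau$ cannot be built from the entries of $\phi$.
We keep $\tau$ fixed and let the parabolic subgroup depend on $\phi$.
The level is no longer an ideal, but an additive subgroup of $K$ which multiplications preserve up to finite index.
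The general plan of producing unipotent elements and then generating an arithmetic group by them goes back to~\cite{venkataramana}; the generation theorem we use is due to M.~S.~Raghunathan~\cite{raghunathan}.

The main theorem has the following consequences:
\begin{itemize}
\item the standard description for all $K$-forms of types $\mathrm B_n$ ($n\ge3$), $\mathrm C_n$ ($n\ge4$), $\mathrm D_n$ ($n\ge6$), $\mathrm E_7$, $\mathrm E_8$, $\mathrm F_4$, $\mathrm G_2$, with no isotropy assumption (Corollary~\ref{types});
\item a description of the totally disconnected locally compact groups into which our $S$-arithmetic groups map densely (Corollary~\ref{completions}).
\end{itemize}

\section{Basic Definitions}

We write $[x,y]=xyx^{-1}y^{-1}$.
For subgroups $A,B$ of a group, $A\preceq B$ means that $A\cap B$ has finite index in $A$.
This relation is transitive and is preserved by homomorphisms.
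The subgroups are \emph{commensurable} if $A\preceq B\preceq A$.
A subgroup $\Gamma$ \emph{commensurates} $\Lambda$ if $\gamma\Lambda\gamma^{-1}$ is commensurable with $\Lambda$ for all $\gamma\in\Gamma$.

Throughout, $K$ is a global function field of characteristic $p$, and $G\le\SL_n$ is a simply connected absolutely almost simple $K$-group of $K$-rank at least $2$.

\subsection{Arithmetic Subgroups}

For a set $S$ of places, $R_S$ is the ring of elements of $K$ having no poles outside $S$.
We abbreviate $R_{\{v\}}$ to $R_v$.
The completion at $v$ is $K_v$, and its valuation ring is $\mathcal O_v$.
The additive groups $rR_S$, $r\in K^\times$, are all commensurable.

Let $S$ be nonempty and let $X\le G$ be a $K$-subgroup.
A subgroup of $X(K)$ is \emph{$S$-arithmetic} if it is commensurable with $X(R_S)=X(K)\cap\SL(n,R_S)$.
This notion does not depend on the matrix realization of $X$~\cite[I.3.1]{margulis}.
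In particular, $G(K)$ commensurates $G(R_S)$, and the $S$-arithmetic subgroups of a vector group $K^d$ are the subgroups commensurable with $R_S^d$.

The nonzero ideals of $R_v$ form a basis of neighbourhoods of $0$ for a ring topology on $K$, which we call the \emph{$v$-topology}.
(It comes from the places \emph{other} than $v$.)
It induces a topology on the $K$-points of each affine $K$-variety, and $K$-morphisms are continuous.
A subgroup of $X(K)$ is $v$-open exactly when it contains a principal congruence subgroup of $X(R_v)$.
An additive subgroup of finite index in $R_v$ need not be $v$-open.

We fix an $S$-arithmetic subgroup $\Gamma\le G(K)$.
Up to the end of Section~\ref{sec-level}, the letter $\Lambda$ denotes a subgroup of $G(K)$ commensurated by $\Gamma$.
Then $\Gamma$ also commensurates all subgroups of finite index in $\Lambda$ and all intersections $\Lambda\cap G(R_{S_0})$.

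\begin{lemma}\label{words}
Let $w(x)$ be a word in $x^{\pm1}$ with constants from $\Gamma$ such that $w(1)=1$.
Then $w(\Lambda')\subset\Lambda$ for some subgroup $\Lambda'\le\Lambda$ of finite index.
\end{lemma}
\begin{proof}
Write $w(x)$ as a product of factors $\gamma_ix^{\pm1}\gamma_i^{-1}$ with $\gamma_i\in\Gamma$, and put $\Lambda'=\Lambda\cap\bigcap_i\gamma_i^{-1}\Lambda\gamma_i$.
\end{proof}

\subsection{Root Subgroups}

We use the structure theory of~\cite{borel-tits}.
Let $T\le G$ be a maximal split torus and $\Phi$ the relative root system.
It is irreducible of rank at least $2$.
The root subgroup $U_\alpha$ has weights $\alpha$ and, possibly, $2\alpha$.
Put $\Phi'=\{\alpha\in\Phi\mid2\alpha\notin\Phi\}$.
Then $\Phi'=\Phi$, unless $\Phi=\mathrm{BC}_\ell$ and $\Phi'=\mathrm C_\ell$.
Roots of maximal length are called \emph{long}.

For $\alpha\in\Phi'$ the group $U_\alpha$ is a vector group on which $T$ acts by scalars, and we often write it additively.
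A \emph{root line} is a one-dimensional $K$-subspace of such a group.
Any finitely many $K$-points of these groups can be moved into $\Gamma$ by a common nonzero scalar.
For every $\alpha\in\Phi$ the variety $U_\alpha$ is an affine space, so $U_\alpha(R_S)$ is Zariski dense in it.
By connectedness the same holds for $\Gamma\cap U_\alpha(K)$.
Hence $\Gamma$ is Zariski dense in $G$.

A \emph{plane subsystem} is an irreducible root subsystem $\Psi\subset\Phi'$ of rank $2$ with $\Psi=\Phi\cap\Z\Psi$.
Two roots of $\Phi'$ which are neither proportional nor orthogonal lie in a plane subsystem.
Its type is $\mathrm A_2$ or $\mathrm C_2$, unless $\Phi=\mathrm G_2$.
The long roots of $\mathrm G_2$ form a plane subsystem of type $\mathrm A_2$.
Thus every long root lies in a plane subsystem of type $\mathrm A_2$ or $\mathrm C_2$.
A basis $(\alpha,\beta)$ of a plane subsystem is always ordered so that $|\alpha|\le|\beta|$.

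The next statement is~\cite[Th\'eor\`eme 7.2]{borel-tits} (see also~\cite[Theorem C.2.30]{cgp}), applied to the reductive group generated by the centralizer of $T$ and the $U_\gamma$, $\gamma\in\Psi$.

\begin{proposition}\label{split}
Let $(\alpha,\beta)$ be a basis of a plane subsystem $\Psi$, and let $X_\alpha\le U_\alpha$ and $X_\beta\le U_\beta$ be arbitrary root lines.
There is a split semisimple $K$-subgroup $F\le G$ with root system $\Psi$ whose root subgroups are root lines $X_\gamma\le U_\gamma$, $\gamma\in\Psi$, including the two given ones.
\end{proposition}

We call $F$ a \emph{split subgroup} and choose linear parametrizations $x_\gamma\colon K\to X_\gamma(K)$ satisfying the Chevalley relations.

Let $U^\pm$ be the subgroups generated by the $U_\alpha$ with $\pm\alpha>0$.
Raghunathan's theorem~\cite{raghunathan} for a single place reads as follows.

\begin{proposition}\label{generation}
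Any two $v$-open subgroups of $U^+(R_v)$ and $U^-(R_v)$ generate a subgroup of finite index in $G(R_v)$.
\end{proposition}

\subsection{Commutator Relations}

Let $(\alpha,\beta)$ be a basis of a plane subsystem of type $\mathrm A_2$ or $\mathrm C_2$.
In the second case put $\theta=2\alpha+\beta$.
In a split subgroup we have, respectively,
\begin{align}
[x_\alpha(a),x_\beta(b)]&=x_{\alpha+\beta}(\pm ab),\label{A2}\\
[x_\alpha(a),x_\beta(b)]&=x_{\alpha+\beta}(\pm ab)\,x_\theta(\pm a^2b).\label{C2}
\end{align}

\begin{lemma}\label{relations}
Let $a\in U_\alpha(K)$ and $b\in U_\beta(K)$.
\begin{itemize}
\item In type $\mathrm A_2$, the commutator $[a,b]\in U_{\alpha+\beta}(K)$ is bilinear in $a,b$.
\item In type $\mathrm C_2$, we have $[a,b]=m(a,b)\,q(a,b)$, where $m(a,b)\in U_{\alpha+\beta}(K)$ is bilinear, and $q(a,b)\in U_\theta(K)$ is quadratic in $a$ and linear in $b$.
\end{itemize}
If $a$ and $b$ are nonzero, then all these components are nonzero.
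\end{lemma}
\begin{proof}
The component in $U_{i\alpha+j\beta}$ is a $T$-equivariant polynomial map, so it has bidegree $(i,j)$.
For the last claim, apply \eqref{A2} or \eqref{C2} in a split subgroup containing $a$ and $b$.
\end{proof}

In type $\mathrm A_2$ put $N=W=U_\alpha U_{\alpha+\beta}$.
In type $\mathrm C_2$ put $N=U_\alpha U_{\alpha+\beta}U_\theta$ and $W=N/U_\theta$.
In both cases $W\cong U_\alpha\times U_{\alpha+\beta}$, and we have a homomorphism $\pr\colon N\to U_\alpha$.
The algebraic group $G_\beta=\langle U_\beta,U_{-\beta}\rangle$ normalizes $N$.
Its action on $W$ commutes with the torus $(\operatorname{Ker}\beta)^\circ$, which acts by scalars, so it defines a representation
\[\rho\colon G_\beta\to\GL(W).\]
The \emph{partner} of the basis $(\alpha,\beta)$ is the basis $(\alpha+\beta,-\beta)$.
It has the same $N$, $W$ and $\theta$, and passing to the partner is an involution.
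Let $m',q'$ be the maps of Lemma~\ref{relations} for the partner.

The following identity separates the two factors in \eqref{C2}.
Manipulations of this kind are familiar from the normal structure of symplectic groups, cf.~\cite{costa-keller}.

\begin{lemma}\label{separation}
In type $\mathrm C_2$, let $u\in N(K)$, $b\in U_\beta(K)$, $b'\in U_{-\beta}(K)$ and $r\in K$. Then
\[[[u,rb],b']\cdot[[u,b],rb']^{-1}=(r^2-r)\,q'\bigl(m(\pr u,b),b'\bigr)\in U_\theta(K).\]
If $\pr u=x_\alpha(a)$, $b=x_\beta(s)$ and $b'=x_{-\beta}(s')$ lie in a split subgroup, this element is $x_\theta(\pm(r^2-r)s^2s'a^2)$.
\end{lemma}
\begin{proof}
Put $c=m(\pr u,b)$.
The group $U_{\alpha+\beta}$ commutes with $U_\beta$, and $U_\theta$ commutes with $N$ and $U_{\pm\beta}$.
Hence $[u,b]=[\pr u,b]$ and $[[u,b],b']=m'(c,b')\,q'(c,b')$.
Replacing $b$ by $rb$ multiplies these two factors by $r$ and $r^2$.
Replacing $b'$ by $rb'$ multiplies both by $r$.
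\end{proof}

\section{Additive Subgroups of a Function Field}

\subsection{Almost Invariant Subgroups}

\begin{lemma}\label{almost-invariant}
Let $A\le K$ be an additive subgroup such that $A\cap R_{S_0}$ is infinite for some finite $S_0$.
Suppose that the elements $r$ with $rA\preceq A$ generate $K$ as a field.
Then $R_v\preceq A$ for some place $v$.
\end{lemma}
\begin{proof}
Take $S_0$ minimal. It is nonempty, since the field of constants is finite.
The hypotheses pass to $A\cap R_{S_0}$, so assume $A\le R_{S_0}$.
By minimality, for each $w\in S_0$ only finitely many elements of $A$ are integral at $w$.
Since the residue field is finite, it follows that
\begin{equation}\label{discrete}
\text{every subset of $A$ bounded at some $w\in S_0$ is finite.}
\end{equation}
Fix $v\in S_0$ and put $K_k=\{x\in K\mid\ord_vx\ge-k\}$ for $k\in\Z$.
\begin{enumerate}
\item \emph{We have $rA\preceq A$ for all $r\in K$.}
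Such $r$ form a subring, so it is enough to treat inverses.
Let $r\ne0$ and $rA\preceq A$.
The index $[K_{k+1}:K_k]$ is finite and independent of $k$, whence
\[|rA\cap K_k|=|A\cap K_{k+\ord_vr}|\ge c\,|A\cap K_k|\]
with $c>0$ independent of $k$.
So the index of $A\cap rA\cap K_k$ in $A\cap K_k$ is at most $[rA:A\cap rA]/c$ for all $k$.
Thus $A\preceq rA$, that is, $r^{-1}A\preceq A$.

Consequently, for each $r\in K$ there is a finite set $E_r\subset K$ such that $ra+E_r$ meets $A$ for every $a\in A$.

\item \emph{We have $S_0=\{v\}$.}
Suppose $w\in S_0$, $w\ne v$, and choose $r$ with $|r|_v\le1<|r|_w$.
By \eqref{discrete} some $a_0\in A$ is nonzero and larger at $w$ than all elements of $E_r$.
Choose successively $a_{k+1}\in A\cap(ra_k+E_r)$.
Then $|a_k|_w=|r|_w^k|a_0|_w$, so the $a_k$ are distinct.
But they are bounded at $v$ by the ultrametric inequality, contrary to \eqref{discrete}.

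\item \emph{The index of $A$ in $R_v$ is finite.}
Choose $t\in K$ with $\ord_vt=-1$, and $\varepsilon\in K$ whose residue at $v$ generates the multiplicative group of the residue field.
Take a nonzero $a_0\in A$ larger at $v$ than all elements of $E_t\cup E_\varepsilon$.
By induction, for all $i,j\ge0$ there is $a\in A$ with $|a-t^i\varepsilon^ja_0|_v<|a|_v$.
So any $x\in R_v$ with $|x|_v\ge|a_0|_v$ can be made smaller at $v$ by subtracting an element of $A$.
Hence $R_v$ is the sum of $A$ and the finite group $\{x\in R_v\mid|x|_v<|a_0|_v\}$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Products and Squares}

\begin{lemma}\label{products}
Let $A,B\le K$ be additive subgroups with $R_v\preceq A$ and $R_v\preceq B$.
Then the additive group $C$ generated by the products $ab$, $a\in A$, $b\in B$, is $v$-open.
\end{lemma}
\begin{proof}
We may assume $A,B\le R_v$.
Then $C$ has finite index in $R_v$, as it contains $aB$ for some $a\ne0$.
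Let $b_1,\dots,b_k$ represent the cosets of $B$ in $R_v$.
The elements $a\in A$ with $ab_i\in C$ for all $i$ form a subgroup of finite index in $A$.
A nonzero element of this subgroup satisfies $aR_v\subset C$.
\end{proof}

Fix a non-square $\pi\in K$.
For an additive subgroup $A\le K$, let $Q(A)$ be the additive group generated by all $a^2$ and $\pi a^2$ with $a\in A$.

\begin{lemma}\label{squares}
If $R_v\preceq A$, then $R_v\preceq Q(A)$.
If $A$ is $v$-open, then so is $Q(A)$.
\end{lemma}
\begin{proof}
For odd $p$ the group $Q(A)$ contains all products $ab$ with $a,b\in A$, and Lemma~\ref{products} applies.

Let $p=2$. Since $[K:K^2]=2$, the map $(a,b)\mapsto a^2+\pi b^2$ is an additive bijection $K\times K\to K$. It takes $A\times A$ onto $Q(A)$.
The ring $R_v$ is generated as a module over its subring of squares by finitely many elements $a_i^2+\pi b_i^2$.
Given a nonzero ideal $I$ of $R_v$, choose $r\in R_v\setminus\{0\}$ with all $ra_i,rb_i\in I$.
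Then $r^2R_v\subset Q(I)$, which proves the second claim.
The first one follows, because $Q(A\cap R_v)$ has finite index in the $v$-open group $Q(R_v)$.
\end{proof}

\section{Extracting Root Elements}\label{sec-extraction}

In this section $(\alpha,\beta)$ is a basis of a plane subsystem of type $\mathrm A_2$ or $\mathrm C_2$, and $\beta$ is long.

\subsection{Entering a Parabolic Subgroup}

\begin{lemma}\label{density}
If $\Lambda$ is infinite, then it is Zariski dense in $G$.
\end{lemma}
\begin{proof}
The identity component of the closure of $\Lambda$ is nontrivial and depends only on the commensurability class of $\Lambda$.
So it is normalized by $\Gamma$, hence by $G$.
\end{proof}

\begin{lemma}\label{parabolic}
If $\Lambda$ is infinite, then for some $x\in G(K)$ the group $x^{-1}\Lambda x\cap G_\beta(K)$ contains an element $y$ such that $\rho(y)$ has infinite order.
\end{lemma}
\begin{proof}
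Let $P$ be the parabolic subgroup defined by the roots $\gamma$ with $\langle\gamma,\beta^\vee\rangle\ge0$, and let $V$ be its unipotent radical.
Since $\beta$ is long, it is the only root with $\langle\gamma,\beta^\vee\rangle\ge2$.
Hence $P$ normalizes $U_\beta$ and $V$ centralizes it.
Let $n_\beta\in G(K)$ represent the reflection in $\beta$.
It conjugates $P$ to the opposite parabolic subgroup, so $(x,h)\mapsto xn_\beta h$ is a $K$-isomorphism of $V\times P$ onto an open subset $\mathcal C\subset G$.

Fix $1\ne\tau\in\Gamma\cap U_\beta(K)$.
For $g=xn_\beta h\in\mathcal C$ we have $x^{-1}g\tau g^{-1}x\in U_{-\beta}$, and $x$ commutes with $\tau$.
Thus
\[y(g)=x^{-1}[g,\tau]x\]
defines a $K$-morphism $\mathcal C\to G_\beta$.

The elements of finite order in $\GL(W(K))$ have a common exponent $e$, because their characteristic polynomials have coefficients in the finite field of constants.
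We claim that the open set $\mathcal C'=\{g\in\mathcal C\mid\rho(y(g))^e\ne1\}$ is nonempty.
A split subgroup containing $\tau$ provides a homomorphism $\iota\colon\SL_2\to G_\beta$ with $\iota\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)=\tau$.
By Lemma~\ref{relations} the representation $\rho\iota$ is nontrivial, so its kernel in $\SL(2,K)$ is central.
Take $g=\iota\left(\begin{smallmatrix}1&0\\r&1\end{smallmatrix}\right)$ with $r$ nonconstant.
The Bruhat decomposition in $\SL_2$ shows that $g\in\mathcal C$ and that $y(g)$ is the image of a matrix of trace $2+r^2$.
This matrix has infinite order, so $g\in\mathcal C'$.

By Lemma~\ref{words}, $[g,\tau]\in\Lambda$ for all $g$ in a subgroup $\Lambda'\le\Lambda$ of finite index.
By Lemma~\ref{density} there is $g\in\Lambda'\cap\mathcal C'$, and $y=y(g)$ is as required.
\end{proof}

\subsection{Entering a Root Subgroup}

\begin{lemma}\label{root-subgroup}
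If $\rho(\Lambda\cap G_\beta(K))$ is infinite, then $\Lambda\cap U_\gamma(K)$ is infinite for some long root $\gamma$.
\end{lemma}
\begin{proof}
Choose $u_1,\dots,u_k\in\Gamma\cap N(K)$ whose images $\bar u_i$ form a basis of $W(K)$.
For all $y$ in a subgroup of finite index in $\Lambda\cap G_\beta(K)$, the commutators $[y,u_i]$ lie in $\Lambda\cap N(K)$.
Their images $\rho(y)\bar u_i-\bar u_i$ determine $\rho(y)$.
So the image of $\Lambda\cap N(K)$ in $W(K)$ is infinite.
Passing to the partner basis if necessary, we may assume that $\pr(\Lambda\cap N(K))$ is infinite.
The same then holds for every subgroup of finite index in $\Lambda$.
\begin{itemize}
\item In type $\mathrm A_2$, fix a nonzero $b\in\Gamma\cap U_\beta(K)$.
For $u\in N(K)$ the commutator $[u,b]=[\pr u,b]$ determines $\pr u$, by Lemma~\ref{relations}.
Hence $\Lambda\cap U_{\alpha+\beta}(K)$ is infinite by Lemma~\ref{words}.

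\item In type $\mathrm C_2$, fix $r\in K\setminus\{0,1\}$ and nonzero $b\in U_\beta(K)$, $b'\in U_{-\beta}(K)$ with $b,rb,b',rb'\in\Gamma$.
By Lemma~\ref{relations} the quadratic map
\[f\colon U_\alpha(K)\to U_\theta(K),\qquad f(a)=(r^2-r)\,q'(m(a,b),b'),\]
vanishes only at $0$.
By Lemmas~\ref{words} and~\ref{separation} it takes an infinite additive subgroup $A$ into $\Lambda\cap U_\theta(K)$.
Suppose that the latter group has finite dimension $d$ over $\F_p$.
On an $\F_p$-subspace of $A$ of dimension $2d+1$, the map $f$ is given by $d$ quadratic forms over $\F_p$.
They have a nontrivial common zero by the Chevalley--Warning theorem, a contradiction.\qedhere
\end{itemize}
\end{proof}

\subsection{Entering a Root Line}

An infinite additive subgroup of a vector space may have finite intersection with every line, so one more step is needed.
In the unitary case it is the polarization from~\cite[\S7.1]{danilevich}.

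\begin{lemma}\label{root-line}
If $\Lambda\cap U_\gamma(K)$ is infinite for a long root $\gamma$, then some root line in a long root subgroup has infinite intersection with $\Lambda$.
\end{lemma}
\begin{proof}
We may take $\beta=\gamma$ and assume $\dim U_\beta>1$.
Then in the Tits index of $G$ some simple root which is not orthogonal to the highest root is not distinguished.
By the tables in~\cite{tits-classification}, in relative rank at least $2$ this happens only for the types $\mathrm A^{(d)}$ and $\mathrm C^{(d)}$ with $d>1$, $\mathrm D^{(d)}$ with $d>2$, and ${}^1\mathrm E_{6,2}^{28}$.
The last two do not occur over $K$.
Indeed, a central division algebra over a global field with an involution of the first kind has degree at most $2$, and all simple factors of an anisotropic semisimple $K$-group have type $\mathrm A$ by Harder's theorem~\cite{harder}.

In the remaining cases we construct a long root $\delta$, a division algebra $D$, and linear maps $f_{a,b}\colon U_\beta(K)\to U_\delta(K)$ depending $K$-bilinearly on $a,b\in D$.
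Each $f_{a,b}$ is given by a word whose constants are root elements with parameters $a$ and $b$.
We also find a nonzero $z_0\in U_\delta(K)$ such that, for every linear functional $\phi$ on $U_\beta(K)$, the map $z\mapsto\phi(z)z_0$ is a sum of maps $f_{a,b}$.
\begin{itemize}
\item Let $G=\SL_\ell(D)$, where $\ell\ge3$ and $D$ is central over $K$, and let $U_\beta(K)=1+De_{ij}$.
For $k\ne i,j$ we have
\[[[1+ae_{ki},1+ze_{ij}],1+be_{ji}]=1+azb\,e_{ki}.\]
Put $f_{a,b}(z)=azb$. These maps span $\End_K(D)$, so any nonzero $z_0$ will do.

\item Let $G$ be the special unitary group of a hermitian form over $(D,\sigma)$, where $\sigma$ is an involution of the second kind or the canonical involution of a quaternion algebra.
Then $\Phi'=\mathrm C_\ell$, and we take $\delta=\theta$.
The groups $U_\beta(K)$ and $U_\theta(K)$ are identified with $J=\{z\in D\mid\sigma(z)=-z\}$, and $U_\alpha(K)$ with $D$, so that $q(a,z)=az\sigma(a)$. Put
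\[f_{a,b}(z)=[a+b,z]\,[a,z]^{-1}[b,z]^{-1}=az\sigma(b)-\sigma\bigl(az\sigma(b)\bigr).\]
Let $L$ be the centre of $D$.
Either $L=K$ or $D=J\otimes_KL$, so $\phi$ extends to an $L$-linear functional on $D$.
Choose $d\in D$ with $\sigma(d)\ne d$.
The map $z\mapsto\phi(z)d$ lies in $\End_L(D)$, so it is a sum of maps $z\mapsto az\sigma(b)$.
Hence $z_0=d-\sigma(d)$ has the required property.
\end{itemize}
Now choose a coordinate functional $\phi$ with $\phi(\Lambda\cap U_\beta(K))$ infinite, and write $\phi(z)z_0=\sum_if_{a_i,b_i}(z)$.
Choose $c\in K^\times$ such that the root elements with parameters $ca_i$ and $cb_i$ lie in $\Gamma$.
By Lemma~\ref{words}, $c^2\phi(z)z_0\in\Lambda$ for all $z$ in a subgroup of finite index in $\Lambda\cap U_\beta(K)$.
So $\Lambda\cap Kz_0$ is infinite.
\end{proof}

\section{Computing the Level}\label{sec-level}

\subsection{Split Subgroups of Rank 2}

\begin{proposition}\label{split-level}
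Let $\Lambda\le G(R_{S_0})$ with $S_0$ finite, and let $F$ be a split subgroup of type $\mathrm A_2$ or $\mathrm C_2$.
Suppose that some root subgroup of $F$ has infinite intersection with $\Lambda$.
Then there is a place $v\in S_0$ such that $\Lambda\cap X_\gamma(K)$ is $v$-open in $X_\gamma(K)$ for all roots $\gamma$ of $F$.
\end{proposition}
\begin{proof}
Put
\[A_\gamma=\{a\in K\mid x_\gamma(a)\in\Lambda\},\qquad O=\{s\in K\mid x_\gamma(s)\in\Gamma\text{ for all }\gamma\}.\]
Then $A_\gamma\preceq R_{S_0}$, so a place $v$ with $R_v\preceq A_\gamma$ automatically lies in $S_0$.
The group $O$ is commensurable with $R_S$, so every element of $K$ is a ratio of elements of $O$.
Hence the products $ss'$ with $s,s'\in O$ generate $K$ as a field.

\emph{Type $\mathrm A_2$.}
If the angle between $\gamma$ and $\gamma'$ is $60^\circ$, then \eqref{A2} and Lemma~\ref{words} give $sA_\gamma\preceq A_{\gamma'}$ for $s\in O$.
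Therefore $ss'A_\gamma\preceq A_\gamma$.
By Lemma~\ref{almost-invariant} there is a place $v$ such that $R_v\preceq A_\gamma$ for one root $\gamma$, and then for all of them.
Finally, $A_{\alpha+\beta}$ contains $A_\alpha A_\beta$ for every basis $(\alpha,\beta)$, so it is $v$-open by Lemma~\ref{products}.

\emph{Type $\mathrm C_2$.}
For a basis $(\alpha,\beta)$, with $\theta=2\alpha+\beta$, consider the additive group
\[B(\alpha,\beta)=\{a\in K\mid x_\alpha(a)x_\theta(z)\in\Lambda\text{ for some }z\in K\}.\]
It contains $A_\alpha$, and $B(\alpha,\beta)\preceq R_{S_0}$.
From \eqref{C2} and Lemma~\ref{words} we get, for $s\in O$,
\begin{align}
sA_\beta&\preceq B(\alpha+\beta,-\beta),\label{B1}\\
sB(\alpha,\beta)&\preceq B(\alpha+\beta,-\beta),\label{B2}\\
A_\beta\,B(\alpha,\beta)&\subset B(\alpha+\beta,-\beta).\label{B3}
\end{align}
\begin{enumerate}
\item By the hypothesis and \eqref{B1}, some $B=B(\alpha,\beta)$ is infinite.
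Applying \eqref{B2} twice, we get $ss'B\preceq B$ for $s,s'\in O$.
By Lemma~\ref{almost-invariant}, $R_v\preceq B$ for some place $v$, which we now fix.

\item \emph{For any basis, $R_v\preceq B(\alpha,\beta)$ implies $R_v\preceq A_\theta$.}
Fix $r\in K\setminus\{0,1\}$ and nonzero $s,s'$ such that
\[s,\ rs\in O,\qquad s',\ rs',\ \pi s',\ r\pi s'\in O.\]
Put $c=(r^2-r)s^2s'$.
Apply Lemma~\ref{words} to the words of Lemma~\ref{separation} with parameters $(s,s')$ and $(s,\pi s')$.
We obtain $cQ(B')\subset A_\theta$ for a subgroup $B'\le B(\alpha,\beta)$ of finite index.
It remains to use Lemma~\ref{squares}.

\item The root $\theta$ is the long root of two bases.
Applying \eqref{B1} to them, and step~2 to their partners, we see that $R_v\preceq A_\theta$ implies the same for both long roots orthogonal to $\theta$.
So $R_v\preceq A_\gamma$ for all long $\gamma$.
By \eqref{B1}, $R_v\preceq B(\alpha,\beta)$ for all bases.
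By \eqref{B3} and Lemma~\ref{products}, all the groups $B(\alpha,\beta)$ are $v$-open.

\item Repeat step~2, now choosing $s,rs\in A_\beta$ and $s',rs',\pi s',r\pi s'\in A_{-\beta}$.
This is possible by step~3.
The constants of the two words now lie in $\Lambda$, so we may take $B'=B(\alpha,\beta)$.
By Lemma~\ref{squares}, $A_\gamma$ is $v$-open for all long $\gamma$.

\item Fix a nonzero $a\in B(\alpha,\beta)$.
By \eqref{C2}, $x_{\alpha+\beta}(\pm ab)x_\theta(\pm a^2b)\in\Lambda$ for all $b\in A_\beta$.
Hence $A_{\alpha+\beta}$ contains the $v$-open group $a(A_\beta\cap a^{-2}A_\theta)$.
This covers all short roots.\qedhere
\end{enumerate}
\end{proof}

\subsection{Arbitrary Root Subgroups}

\begin{proposition}\label{level}
Let $\Lambda\le G(R_v)$, and suppose that some root line in a long root subgroup has infinite intersection with $\Lambda$.
Then $\Lambda\cap U_\gamma(K)$ is $v$-open in $U_\gamma(K)$ for all $\gamma\in\Phi$.
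\end{proposition}
\begin{proof}
The hypotheses pass to subgroups of finite index in $\Lambda$, so each step below applies to them as well.
The word ``small'' refers to the $v$-topology.
\begin{itemize}
\item Let $\Sigma=\Phi'$ if $\Phi\ne\mathrm G_2$, and let $\Sigma$ be the set of long roots otherwise.
Call $\gamma\in\Sigma$ \emph{marked} if some root line in $U_\gamma$ has infinite intersection with $\Lambda$.
Let $\Psi\subset\Sigma$ be a plane subsystem containing a marked root.
Include this root in a basis of $\Psi$, and the corresponding line in a split subgroup.
By Proposition~\ref{split-level} all roots of $\Psi$ are marked.
Since $\Sigma$ is irreducible, all its roots are marked.

Now let $X$ be any root line in $U_\gamma$, $\gamma\in\Sigma$.
Include $\gamma$ in a basis of a plane subsystem contained in $\Sigma$.
The other root of this basis is marked.
By Propositions~\ref{split} and~\ref{split-level}, $\Lambda\cap X(K)$ is $v$-open in $X(K)$.
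As $U_\gamma$ is a direct sum of root lines, the claim holds for $\gamma\in\Sigma$.

\item Let $\Phi=\mathrm G_2$.
Every root line lies in a split subgroup of type $\mathrm G_2$, so it suffices to treat the short root subgroups of such a subgroup.
For a basis $(\alpha,\beta)$ we have $[x_\alpha(s),x_\beta(b)]=d(s,b)\,l(s,b)$, where
\[d(s,b)=x_{\alpha+\beta}(\pm sb)\,x_{2\alpha+\beta}(\pm s^2b),\]
and $l(s,b)$ is a product of long root elements with parameters polynomial in $b$ and vanishing at $b=0$.
Suppose $x_\alpha(s)\in\Gamma$.
By Lemma~\ref{words} and the previous step, both the commutator and $l(s,b)$ lie in $\Lambda$ for small $b$. Hence so does $d(s,b)$.
Choose $r\ne0,1$ and $s\ne0$ with $x_\alpha(s),x_\alpha(rs)\in\Gamma$. Then
\[d(s,rb)^{-1}d(rs,b)=x_{2\alpha+\beta}\bigl(\pm(r^2-r)s^2b\bigr)\in\Lambda\]
for small $b$. Every short root has the form $2\alpha+\beta$ for some basis.

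\item Let $\Phi=\mathrm{BC}_\ell$.
By symmetry it remains to treat the root $e_1$.
Put $W_i=U_{e_i}/U_{2e_i}$ for $i=1,2$.
The vector group $W_1\times W_2$ is the quotient of $U_{e_1}U_{e_2}U_{e_1+e_2}$ by $U_{2e_1}U_{2e_2}U_{e_1+e_2}$.
Let $x_\pm$ be the parametrizations for the roots $\pm(e_1-e_2)$ in some split subgroup.
By $T$-equivariance, $x_+(r)$ acts on $W_1\times W_2$ as $1+rE$ for a linear map $E\colon W_2\to W_1$, and $x_-(r)$ fixes $W_2$ pointwise.
The Weyl element $x_+(1)x_-(-1)x_+(1)$ interchanges $W_1$ and $W_2$ and fixes $\operatorname{Ker}E$.
So $E$ is bijective.

Choose $c_1,\dots,c_k\in\Gamma\cap U_{e_2}(K)$ whose images $\bar c_i$ form a basis of $W_2(K)$.
Write $[x_+(r),c_i]=f_i(r)g_i(r)$ with $f_i(r)\in U_{e_1}$ and $g_i(r)\in U_{e_1+e_2}$.
By Lemma~\ref{words} and the first step, the commutator and $g_i(r)$ lie in $\Lambda$ for small $r$. Hence so does $f_i(r)$.
The image of $f_i(r)$ in $W_1$ is $rE\bar c_i$. Therefore
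\[\mathbb A^k\times U_{2e_1}\to U_{e_1},\qquad(r_1,\dots,r_k,z)\mapsto f_1(r_1)\cdots f_k(r_k)\,z\]
is an isomorphism of $K$-varieties.
It is a homeomorphism on $K$-points and takes a neighbourhood of the origin into $\Lambda$.\qedhere
\end{itemize}
\end{proof}

\section{Proof of the Standard Description}

\subsection{Overgroups of Arithmetic Groups}

We need the following known facts. Note that $G$ is isotropic over every $K_w$.
\begin{itemize}
\item For each place $v$, the group $G(K)$ is dense in the restricted product of the $G(K_w)$, $w\ne v$ (strong approximation,~\cite{prasad-sa}).
\item Proper normal subgroups of $G(K_w)$ are central~\cite[I.1.5, I.2.3]{margulis}, and proper open subgroups are compact~\cite{prasad-tits}.
\item For almost all $w$, the group $G(\mathcal O_w)$ is a maximal compact subgroup of $G(K_w)$~\cite[\S3]{tits-local}.
\end{itemize}
The argument in the next lemma is known; in characteristic $0$ it is attributed to Venkataramana, see~\cite{lz}.

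\begin{lemma}\label{overgroups}
Let $\Lambda\le G(K)$ be any subgroup with $G(R_v)\preceq\Lambda$.
Then $\Lambda$ is $S'$-arithmetic for some set $S'$ containing $v$.
\end{lemma}
\begin{proof}
Let $L$ be the closure of $\Lambda$ in the restricted product of the $G(K_w)$, $w\ne v$, and put $\Omega=\prod_{w\ne v}G(\mathcal O_w)$.
By strong approximation $G(R_v)=G(K)\cap\Omega$ is dense in $\Omega$.
So $L\cap\Omega$ is closed of finite index in $\Omega$, and $L$ is open.
Let $L_w$ be the projection of $L$ to $G(K_w)$, and let $S'$ consist of $v$ and all $w$ with $L_w$ noncompact.

For $w\in S'\setminus\{v\}$ we have $L_w=G(K_w)$.
The subgroup $L\cap G(K_w)$ is open and normal in $L_w$, so it is all of $G(K_w)$.
For $w\notin S'$ the group $L_w$ is compact, and for almost all such $w$ it contains $G(\mathcal O_w)$ and hence equals it.
Thus $L$ is the direct product of the restricted product over $S'\setminus\{v\}$ and a compact open subgroup of the restricted product over the places outside $S'$.
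It follows that $\Delta=G(K)\cap L$ is $S'$-arithmetic.

Since $\Lambda$ is dense in $L$, we have $\Delta=\Lambda\,(\Delta\cap\Omega)$.
As $\Delta\cap\Omega\le G(R_v)\preceq\Lambda$, the index of $\Lambda$ in $\Delta$ is finite.
\end{proof}

\subsection{The Main Theorem}

\begin{theorem}\label{main}
Let $G$ be a simply connected absolutely almost simple group of $K$-rank at least $2$ over a global function field $K$.
Let $S$ be a nonempty set of places and $\Gamma\le G(K)$ an $S$-arithmetic subgroup.

A subgroup $\Lambda\le G(K)$ is commensurated by $\Gamma$ if and only if it is finite or $S'$-arithmetic for a nonempty set of places $S'$.
In the second case $S'$ is unique, and $S'\subset S$ if $\Lambda\le\Gamma$.
\end{theorem}
\begin{proof}
Finite and $S'$-arithmetic subgroups are commensurated by the whole of $G(K)$.

Conversely, let $\Lambda$ be infinite and commensurated by $\Gamma$.
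Choose a basis $(\alpha,\beta)$ as in Section~\ref{sec-extraction}.
Conjugating $\Lambda$ and $\Gamma$ by the same element of $G(K)$ changes neither the hypothesis nor the conclusion.
So by Lemma~\ref{parabolic} we may assume that $\rho(y)$ has infinite order for some $y\in\Lambda\cap G_\beta(K)$.
Choose a finite $S_0$ with $y\in G(R_{S_0})$ and put $\Lambda_0=\Lambda\cap G(R_{S_0})$.

By Lemmas~\ref{root-subgroup} and~\ref{root-line}, $\Lambda_0$ has infinite intersection with a root line $X$ in a long root subgroup.
This line lies in a split subgroup of type $\mathrm A_2$ or $\mathrm C_2$.
By Proposition~\ref{split-level}, $\Lambda_0\cap X(K)$ is $v$-open in $X(K)$ for some place $v$.
Hence $\Lambda_1=\Lambda\cap G(R_v)$ also has infinite intersection with $X(K)$, and Proposition~\ref{level} applies to it.
As varieties, $U^\pm$ are products of root subgroups, so $\Lambda_1\cap U^\pm(K)$ are $v$-open in $U^\pm(K)$.
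Proposition~\ref{generation} gives $G(R_v)\preceq\Lambda$, and $\Lambda$ is $S'$-arithmetic by Lemma~\ref{overgroups}.

An $S'$-arithmetic group is bounded at every place outside $S'$, and its intersection with a root line is unbounded at every place of $S'$.
This proves the last two claims.
\end{proof}

\begin{corollary}\label{types}
The conclusion of Theorem~\ref{main} holds for every simply connected absolutely almost simple $K$-group of type $\mathrm B_n$ ($n\ge3$), $\mathrm C_n$ ($n\ge4$), $\mathrm D_n$ ($n\ge6$), $\mathrm E_7$, $\mathrm E_8$, $\mathrm F_4$ or $\mathrm G_2$.
\end{corollary}
\begin{proof}
We check that the $K$-rank $r$ is at least $2$, using the tables in~\cite{tits-classification}.
By~\cite{harder} the anisotropic kernel has only factors of type $\mathrm A$.
For the classical types this gives $n-r\le1$, $n-rd\le1$ and $n-rd\le3$ respectively, where $d\le2$ is the degree of the underlying division algebra.
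A group of type $\mathrm E_7$ has rank $4$ or $7$, and the remaining groups are split.
\end{proof}

\begin{corollary}\label{completions}
In the setting of Theorem~\ref{main}, let $\phi\colon\Gamma\to H$ be a homomorphism with dense image to a totally disconnected locally compact group.
Then one of the following holds.
\begin{itemize}
\item The group $H$ is discrete and $\phi$ has finite kernel.
\item For some nonempty $S'\subset S$, the quotient of $H$ by a compact normal subgroup is isomorphic to $\mathcal G/Z$.
Here $\mathcal G$ is the restricted product of the $G(K_w)$, $w\in S\setminus S'$, and $Z$ is its centre.
\end{itemize}
\end{corollary}
\begin{proof}
Let $V\le H$ be a compact open subgroup.
The group $\Lambda=\phi^{-1}(V)$ is commensurated by $\Gamma$, and $\phi(\Lambda)$ is dense in $V$.
If $\Lambda$ is finite, the first case holds.

Otherwise $\Lambda$ is $S'$-arithmetic with $\varnothing\ne S'\subset S$.
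The group $\Gamma$ is dense in $\mathcal G$, by strong approximation and because $\mathcal G$ has no proper closed subgroups of finite index.
Let $L$ be the closure of the diagonal image of $\Gamma$ in $H\times\mathcal G$, and let $\Omega\le\mathcal G$ be a compact open subgroup.
The preimages of $V$ and $\Omega$ in $\Gamma$ are both $S'$-arithmetic, hence commensurable.
So their closures in $L$, which are the preimages of $V$ and $\Omega$ in $L$, are compact.
Thus both projections of $L$ are proper with dense image, that is, they are quotient maps with compact kernels.
The kernel of $L\to H$ maps onto a compact normal subgroup of $\mathcal G$, which lies in the compact group $Z$.
We obtain a quotient map $H\to\mathcal G/Z$ with compact kernel.
\end{proof}

\end{document}
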